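\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsthm, amssymb, mathtools, enumitem}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem{Cor}[Thm]{Corollary}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\A{\mathcal{A}}
\def\EE{\mathcal{E}}
\def\FF{\mathcal{F}}
\def\O{\mathcal{O}}
\def\CH{\mathrm{CH}}
\def\ch{\mathrm{ch}}
\def\td{\mathrm{td}}
\def\Hom{\mathrm{Hom}}
\def\Ext{\mathrm{Ext}}
\def\Supp{\mathrm{Supp}\,}
\def\ra{\rightarrow}

\title{Voisin's conjectures for moduli spaces on Kuznetsov components via lattice triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Moduli spaces of stable objects in the Kuznetsov components of cubic and Gushel--Mukai fourfolds form two infinite series of locally complete families of polarized hyper-K\"ahler manifolds. We prove two conjectures of Voisin for every polarized manifold in these deformation classes: it is surface decomposable, and for each $i$ up to half its dimension it contains a subvariety of codimension $i$ swept out by constant cycle subvarieties of dimension $i$. The main step is to write a general stable object as an extension of two stable objects with shorter Mukai vectors. This also gives the sheaf/cycle correspondence conjectured by Shen and Yin for very general cubic fourfolds.
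\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a complex projective hyper-K\"ahler manifold of dimension $2n$, with symplectic form $\sigma$. A \emph{constant cycle subvariety} of $X$ is a subvariety whose points are all rationally equivalent in $X$. By a theorem of Mumford from 1968, $\sigma$ vanishes on such a subvariety. More generally, a subvariety swept out by constant cycle subvarieties of dimension $i$ has codimension at least $i$ \cite{Voi16}.

On the Hilbert scheme of $n$ points of a K3 surface, this bound is attained by placing $i$ of the points on a rational curve. Voisin conjectured that it is always attained. The conjecture is the starting point of her approach to the splitting of $\CH_0(X)$.

\begin{Conj}[\cite{Voi16}, Conjecture 0.4]\label{conj:A}
For each $0\leq i\leq n$, there is a subvariety of $X$ of codimension $i$ which is swept out by constant cycle subvarieties of dimension $i$.
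\end{Conj}

She later proposed that a second feature of Hilbert schemes is also general.

\begin{Conj}[\cite{Voi22}]\label{conj:B}
The manifold $X$ is \emph{surface decomposable}. That is, there are a smooth projective variety $\Gamma$, smooth projective surfaces $B_1,\dots,B_n$ with holomorphic two-forms $\sigma_j$, and generically finite surjective morphisms
\[
\pi\colon\Gamma\ra X,\qquad (b_1,\dots,b_n)\colon\Gamma\ra B_1\times\cdots\times B_n
\]
such that $\pi^*\sigma=\sum_j b_j^*\sigma_j$.
\end{Conj}

The difficulty is that a very general polarized deformation of a Hilbert scheme has no associated K3 surface. Locally complete families in arbitrarily large dimension were constructed in \cite{BLMNPS,PPZ}, as moduli spaces of Bridgeland stable objects in the Kuznetsov component $\A\subset D^b(Y)$ of a cubic or Gushel--Mukai fourfold $Y$. Each pair of coprime integers $(a,b)$ gives a family of manifolds of dimension $2m+2$ with the following invariants.
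\begin{center}
\begin{tabular}{|c|c|c|}
\hline
$Y$ & $m$ & (degree, divisibility) \\
\hline\hline
cubic & $a^2+ab+b^2$, prime to $3$ & $(6m,\,2m)$ \\
\hline
cubic & $a^2+ab+b^2$, divisible by $3$ & $(2m/3,\,2m/3)$ \\
\hline
Gushel--Mukai & $a^2+b^2$ & $(2m,\,m)$ \\
\hline
\end{tabular}
\end{center}
We say that a polarized hyper-K\"ahler manifold is of \emph{Kuznetsov type} if it lies in a component of the moduli space dominated by one of these families. Our main result proves both conjectures for all such manifolds.

\begin{Thm}[see Theorem \ref{thm:main}]\label{intro:main}
Conjectures \ref{conj:A} and \ref{conj:B} hold for every polarized hyper-K\"ahler manifold of Kuznetsov type. Each such manifold is swept out by Lagrangian subvarieties.
\end{Thm}

We derive this from a bound on the Chern character of an object of $\A$ in terms of its self-extensions. For cubic fourfolds the bound takes the following form, which was predicted by Shen and Yin \cite[Conjecture 0.1]{SY}.

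\begin{Thm}[see Theorem \ref{thm:cycle} and Corollary \ref{cor:SY}]\label{intro:SY}
Let $Y$ be a very general cubic fourfold with hyperplane class $H$, and let $D$ be a uniruled prime divisor in its Fano variety of lines. If $E\in\A$ and $\dim\Ext^1(E,E)=2d$, then
\[
\ch_3(E)\equiv\pm[l_1]\pm\cdots\pm[l_d] \mod \Q H^3
\]
in $\CH_1(Y)_\Q$ for some lines $l_1,\dots,l_d\in D$.
\end{Thm}

The bound is proved by induction on the square of the Mukai vector. The induction rests on the next statement.

\begin{Thm}[see Propositions \ref{prop:triangle}, \ref{prop:A2} and \ref{prop:A1}]\label{intro:triangle}
Let $Y$ be a very general cubic or Gushel--Mukai fourfold, and let $v$ be a Mukai vector with $v^2>2$. A general stable object $E\in\A$ of class $v$ fits into an exact triangle $E_1\ra E\ra E_2$, where $E_1,E_2$ are stable and $v(E_1)^2,v(E_2)^2<v^2$.
\end{Thm}

In such a triangle $\chi(E_1,E)$ is negative, so Riemann--Roch does not supply the morphism $E_1\ra E$. We find it by showing that a Chern class acts nontrivially on a power of the symplectic form. We then shrink the lattice triangle with vertices $0,v(E_1),v$ until the cone of the morphism is forced to be stable.

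Our results do not cover the other polarized manifolds of K3$^{[n]}$-type, and Theorem \ref{intro:SY} is proved only for very general cubics.

\subsection*{Related work}
Voisin proved both conjectures for Fano varieties of lines and for the eightfolds of Lehn--Lehn--Sorger--van Straten, and Conjecture \ref{conj:B} for double EPW sextics \cite{Voi16,Voi22}. Zhang \cite{Zha} found a constant cycle surface in the latter. Conjecture \ref{conj:A} holds for moduli spaces of stable objects on K3 surfaces by \cite{OG13,Voi15,SYZ,MZ}, and its case $i=1$ is studied in \cite{CMP}. The sheaf/cycle correspondence in Kuznetsov components was verified for objects coming from curves of low degree in \cite{SY,Zha}. Lagrangian subvarieties of the moduli spaces considered here were constructed from hyperplane sections in \cite{FGLZ,LLPZ}.

We borrow two ideas from these papers. Cutting with constant cycle curves, as in Lemma \ref{lem:cut} and Section \ref{sec:voisin}, goes back to O'Grady and Voisin \cite{OG13,Voi15}, and was developed in \cite{SYZ,SY}. Induction along lattice triangles appears in \cite{LLPZ}, where triangles without interior lattice points are used to construct stable objects as extensions. Our triangles are usually large, because we need to decompose the general stable object.

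\subsection*{Organization}
Section \ref{sec:setup} sets up the moduli spaces and the filtration on cycle classes. Section \ref{sec:triangles} constructs triangles of stable objects. Section \ref{sec:four} treats the moduli spaces of dimension four, which start the induction. Section \ref{sec:main} proves the theorems above, and Section \ref{sec:future} lists some remaining questions.

\section{Stable objects and their cycle classes}\label{sec:setup}

\subsection{Kuznetsov components}

From now on, $Y$ is a very general cubic or Gushel--Mukai fourfold over $\C$, and $H$ is its hyperplane class. The only nonzero Hodge numbers $h^{p,q}(Y)$ with $p\neq q$ are $h^{3,1}=h^{1,3}=1$. Fix a generator $\omega$ of $H^{3,1}(Y)$.

The Kuznetsov component $\A$ has Serre functor $[2]$. Its numerical Grothendieck group $\Lambda$ carries the Mukai pairing $(v(E),v(F))=-\chi(E,F)$. It is the positive definite lattice $A_2$ for a cubic and $A_1^{\oplus2}$ for a Gushel--Mukai fourfold. A \emph{root} is a vector of square $2$. For $0\neq v\in\Lambda$ put
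\[
n(v)\coloneqq v^2/2+1,
\]
so that
\begin{equation}\label{eq:n}
n(v_1)+n(v_2)-n(v_1+v_2)=1-(v_1,v_2).
\end{equation}

\begin{Thm}[\cite{BLMS}; \cite{BLMNPS}, Sections 29--31; \cite{PPZ}]\label{thm:moduli}
There is a Bridgeland stability condition on $\A$ whose central charge $Z\colon\Lambda_\R\ra\C$ is an isomorphism, and which has the following properties.
\begin{enumerate}[label=(\alph*)]
\item Stability and semistability are open in families, and simple semistable objects have smooth deformation spaces. The stable objects of class $v$ and of a fixed phase are parametrized by a smooth algebraic space $M(v)$ of finite type, which is empty or of pure dimension $2n(v)$.
\item If $v$ is primitive, then $M(v)$ is a nonempty projective hyper-K\"ahler manifold of K3$^{[n(v)]}$-type and of Picard number one. As $Y$ varies, these manifolds form the locally complete families of the introduction.
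\end{enumerate}
\end{Thm}

We fix this stability condition. The phase in (a) can be changed by any even integer. A \emph{chart} of class $v$ is a smooth irreducible quasi-projective variety, \'etale over $M(v)$, together with a universal family. Finitely many charts cover $M(v)$.

\begin{Lem}\label{lem:twice}
If $\lambda$ is a root, then $M(2\lambda)\neq\emptyset$.
\end{Lem}

\begin{proof}
Two non-isomorphic objects of $M(\lambda)$ have a two-dimensional $\Ext^1$. A non-split extension is simple and semistable, so its deformation space is smooth of dimension $10$. Every simple strictly semistable object of class $2\lambda$ is such an extension, and these depend on at most $4+4+1$ parameters. Hence a general deformation is stable.
\end{proof}

For a root $\lambda$, the fourfold $M(\lambda)$ is a very general Fano variety of lines or a very general double EPW sextic \cite{LPZ,PPZ}. It therefore contains a constant cycle surface $Z_\lambda$, by \cite{Voi08} and \cite{Zha} respectively, and a uniruled prime divisor $D_\lambda$ \cite{CMP}. We fix one of each for every root.

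\subsection{Cycle classes and two-forms}

A \emph{marking} of a smooth variety $T$ is a class $\zeta\in\CH^*(T\times Y)_\Q$. It gives a class $\zeta_u\in\CH^*(Y)_\Q$ for each $u\in T$. It also gives a two-form $\sigma_T$: extend the codimension three part of $\zeta$ to a smooth compactification of $T$, and apply this correspondence to $\omega$. Markings can be added and pulled back.

A family $\EE$ of objects of $\A$ gives the marking $\ch(\EE)$. If $v$ is primitive, then $M(v)$ has a marking with $\zeta_{[E]}=\ch(E)$. To obtain it, choose a smooth projective generically finite cover carrying a universal family, push its marking forward, and divide by the degree. In particular, $\ch(E)$ is constant along $Z_\lambda$.

\begin{Def}
Let $R\subset\CH^*(Y)_\Q$ be the finite-dimensional $\Q$-subspace spanned by the powers of $H$ and the classes $\ch(E)$ with $E\in Z_\lambda$, for all roots $\lambda$. For an object $E\in\A$, and for a point $u$ of a marked variety, we write
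\[
t(E)\coloneqq\ch(E)\bmod R,\qquad t(u)\coloneqq\zeta_u\bmod R.
\]
\end{Def}

\begin{Lem}\label{lem:mumford}
Let $T$ be a smooth irreducible marked variety. Each level set of $t$ is a countable union of closed subsets. If $t$ is constant, then $\zeta_u$ is constant and $\sigma_T=0$.
\end{Lem}

\begin{proof}
Each level set of $u\mapsto\zeta_u$ is a countable union of closed subsets, and $\sigma_T=0$ when $\zeta_u$ is constant, by the theorems of Mumford and Bloch--Srinivas \cite[Chapter 10]{VoiBook}. The lemma follows because $R$ is countable and $T$ is not a countable union of proper closed subsets.
\end{proof}

Thus every linear relation among functions $t$ implies the same relation among two-forms. We will use this without further comment, along with the next two known results.

\begin{Thm}[\cite{KM}, Theorem 4.3; \cite{BD}, Section 5]\label{thm:form}
For a family of stable objects of class $v$ over a smooth variety $T$, the form $\sigma_T$ is the pullback of a symplectic form on $M(v)$.
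\end{Thm}

Here $v$ need not be primitive. The class $\omega$ spans the Hochschild homology group $HH_2(\A)$ and defines the Calabi--Yau structure of $\A$. The form induced by the family is then the Serre duality pairing on $\Ext^1(E,E)$, up to a nonzero constant.

\begin{Thm}[\cite{MZ}; see also \cite{SY} and \cite{FFZ}, Section 5]\label{thm:MZ}
Let $v$ be primitive. If $E,E'\in M(v)$ satisfy $\ch(E)=\ch(E')$ in $\CH^*(Y)_\Q$, then $[E]=[E']$ in $\CH_0(M(v))$.
\end{Thm}

This comes from Markman's formula for the diagonal of $M(v)$ as a Chern class of the relative $\Ext$ complex, which holds in Kuznetsov components as well as on K3 surfaces.

\subsection{The filtration}

The following definition is modelled on \cite{OG13,SY}.

\begin{Def}\label{def:S}
Let $S_k\subset\CH^*(Y)_\Q/R$ be the set of sums $t(x_1)+\cdots+t(x_k)$, where each $x_j$ lies on one of the divisors $D_\lambda$.
\end{Def}

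\begin{Lem}\label{lem:surface}
For each root $\lambda$ there are a smooth projective marked surface $B_\lambda$ and a nef and big divisor $C_\lambda$ on it such that
\[
t(B_\lambda)=t(D_\lambda),\qquad \sigma_{B_\lambda}\neq0,\qquad t=0\text{ on }\Supp C_\lambda.
\]
In particular, $S_k\subset S_{k+1}$.
\end{Lem}

\begin{proof}
Write $X=M(\lambda)$, with symplectic form $\sigma$ and ample class $h$. Let $\nu\colon\widetilde D\ra X$ be a resolution of $D_\lambda$. Since $\nu^*\sigma\neq0$, the maximal rationally connected quotient of $\widetilde D$ is a surface. We may assume that it is given by a morphism $\rho\colon\widetilde D\ra B$ onto a smooth projective surface, with general fibre $\P^1$. Then $\rho_*$ is an isomorphism on $\CH_0\otimes\Q$, and a multisection gives its inverse. So $B$ has a marking with $t\circ\rho=t\circ\nu$ and $\rho^*\sigma_B=\nu^*\sigma$. The refined pullback of $Z_\lambda$ gives a divisor $C=\rho_*\nu^![Z_\lambda]$ supported in $\rho(\nu^{-1}Z_\lambda)$, where $t=0$.

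To see that $C$ is nef and big, let $q$ be the Beauville--Bogomolov form of $X$ and let $q^\vee\in H^4(X,\Q)$ be the dual class. By \cite{OG08},
\[
h^4=3q(h)^2,\qquad q^\vee\alpha\beta=25\,q(\alpha,\beta),\qquad (q^\vee)^2=575.
\]
As $X$ is very general, its Hodge classes of degree four are spanned by $h^2$ and $q^\vee$. Those orthogonal to $\sigma\overline\sigma$ are the multiples of $25h^2-q(h)q^\vee$, a class of square $1200\,q(h)^2$. The nonzero class $[Z_\lambda]$ is one of them, so $Z_\lambda^2>0$. For a divisor $\gamma$ on $B$ we have $\gamma\cdot\sigma_B=0$, so $\nu_*\rho^*\gamma$ is a multiple of $[Z_\lambda]$. The projection formula now gives a numerical equivalence
\[
C\equiv\frac{Z_\lambda^2}{Z_\lambda\cdot h^2}\ \rho_*\nu^*h^2.
\]
The class $\rho_*\nu^*h^2$ is nef, because $(\nu^*h)^2\cdot\rho^*\gamma\geq0$ for each curve $\gamma$. Since $\nu^*h$ is big, we can write $\nu^*h\equiv\rho^*A+N$ with $\Q$-divisors $A$ ample and $N$ effective. Then $\rho_*\nu^*h^2$ is the sum of a positive multiple of $A$ and the effective class $\rho_*(\nu^*h\cdot N)$. Hence it is big.
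\end{proof}

We call the $B_\lambda$ \emph{test surfaces}. For a test surface $B$, write $C\equiv A+N$ with $\Q$-divisors $A$ ample and $N$ effective. Let $B^\circ$ be the complement of $\Supp N$ and of the zeros of $\sigma_B$. A product of test surfaces is marked by the sum of the markings of its factors.

Let $V$ be an irreducible projective variety of dimension $d$ with a nef class $L$. Let $b_s\colon V\ra B_s$, for $1\leq s\leq i\leq d$, be morphisms to test surfaces whose images meet $B_s^\circ$. Then
\begin{equation}\label{eq:compare}
b_1^*C_1\cdots b_i^*C_i\cdot L^{d-i}\ \geq\ b_1^*A_1\cdots b_i^*A_i\cdot L^{d-i}.
\end{equation}
Indeed, if we replace $C_s$ by $A_s$ one index at a time, each difference is the product of the effective divisor $b_s^*N_s$ with nef classes.

\begin{Lem}\label{lem:spread}
Let $T$ be a smooth irreducible marked variety with $t(u)\in S_k$ for very general $u$.
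\begin{enumerate}[label=(\alph*)]
\item There are a smooth irreducible variety $T'$, a projective generically finite surjection $\pi\colon T'\ra T$, and a morphism $b\colon T'\ra B_1\times\cdots\times B_k$ to a product of test surfaces, such that $t\circ\pi=t\circ b$. In particular, $t(u)\in S_k$ for all $u$.
\item If $\sigma_T$ has generic rank $2k$, then $b$ is dominant, and $\ker db=\ker\pi^*\sigma_T$ at a general point.
\end{enumerate}
\end{Lem}

\begin{proof}
For each of the finitely many choices of test surfaces, the equation $t(u)=t(b)$ defines a countable union of closed subsets of $T\times\prod B_j$. One of these subsets surjects onto $T$. Take a resolution of a multisection. Part (b) follows from $\pi^*\sigma_T=\sum b_j^*\sigma_{B_j}$.
\end{proof}

The next lemma is a version of the cutting argument in \cite{OG13,Voi15}.

\begin{Lem}\label{lem:cut}
Let $V\subset B_1\times\cdots\times B_k$ be an irreducible closed subvariety of dimension $i$ which meets $\prod B_j^\circ$. If $t$ is constant on $V$, then its value lies in $S_{k-i}$.
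\end{Lem}

\begin{proof}
Let $p\in V$ be a general point. By Lemma \ref{lem:mumford}, $W=T_pV$ is isotropic in the orthogonal sum of the symplectic planes $W_j=T_{p_j}B_j$. We claim that there are distinct indices $j_1,\dots,j_i$ and linear forms $f_s$ on $W_{j_s}$ which are independent on $W$.

We use induction on $k$. If $W$ projects to zero in $W_k$, discard that factor. Otherwise, note that $\dim(W\cap W_k)\leq1$. Choose a linear form $f$ on $W_k$ which is nonzero on $W$ and injective on $W\cap W_k$. Then $W\cap\ker f$ has dimension $i-1$, and it projects injectively onto an isotropic subspace of $W_1\oplus\cdots\oplus W_{k-1}$. The claim follows.

In a very ample multiple of $A_{j_s}$, choose a curve through $p_{j_s}$ with tangent line $\ker f_s$. The preimages of these curves cut $V$ transversally at $p$, and they move in free linear systems. So $A_{j_1}\cdots A_{j_i}\cdot V>0$, and (\ref{eq:compare}) gives $C_{j_1}\cdots C_{j_i}\cdot V>0$. Hence some point of $V$ has its $j_s$-th coordinate on $\Supp C_{j_s}$ for every $s$. These $i$ coordinates contribute zero to $t$.
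\end{proof}

\section{Triangles of stable objects}\label{sec:triangles}

\subsection{Existence of morphisms}

The following Brill--Noether statement requires no properness. We can therefore apply it to non-primitive classes.

\begin{Prop}\label{prop:BN}
Let $(U',\FF)$ and $(U,\EE)$ be charts of classes $v',v$ and of phases $\phi'<\phi<\phi'+1$. Suppose that
\[
0\leq(v',v)<2\min\{n(v'),n(v)\}.
\]
Then the locus $\{(F,E)\in U'\times U\colon\Hom(F,E)\neq0\}$ has an irreducible component which dominates both $U'$ and $U$. Its codimension is at most $(v',v)+1$.
\end{Prop}

\begin{proof}
Put $r=(v',v)$ and $j=\min\{n(v'),n(v)\}$. Let $K$ be the perfect complex on $U'\times U$ with fibres $\mathrm{R}\Hom(F,E)$. By stability and Serre duality, $\Ext^k(F,E)=0$ for $k\neq0,1$. Locally, $K$ is thus a map from a vector bundle of some rank $e$ to one of rank $e+r$. Our locus is where this map is not injective, so all of its components have codimension at most $r+1$.

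Suppose that no component dominates both factors. After shrinking $U'$ and $U$, the locus is empty. Then $K[1]$ is a vector bundle of rank $r<2j$, and $c_{2j}(-K)=0$.

Choose smooth projective compactifications $P',P$ of $U',U$. Extend $\FF$ and $\EE$ to arbitrary perfect complexes on $P'\times Y$ and $P\times Y$, and extend $K$ accordingly. Consider the ring homomorphism
\[
\Pi\colon H^*(P'\times P,\C)\longrightarrow H^{0,*}(P')\otimes H^{*,0}(P)
\]
given by the K\"unneth and Hodge decompositions. The class $c_{2j}(-K)$ is represented by a cycle whose components each lie over a boundary divisor of $P'$ or of $P$. The Gysin map from a resolution of a divisor has Hodge type $(1,1)$. Hence $\Pi(c_{2j}(-K))=0$.

We now compute this class directly. Since $\ch(\EE)$ is a sum of classes of type $(k,k)$, the Hodge numbers of $Y$ show that its image in $H^{*,0}(P)\otimes H^*(Y)$ is
\[
1\otimes\ch(E)+c\,\sigma_U\otimes\overline\omega,\qquad c^{-1}=\int_Y\omega\,\overline\omega.
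\]
Likewise, the image of $\ch(\FF^\vee)$ in $H^{0,*}(P')\otimes H^*(Y)$ is $1\otimes\ch(F^\vee)-c\,\overline\sigma_{U'}\otimes\omega$. Both $\omega$ and $\overline\omega$ are orthogonal to all classes of type $(k,k)$. Multiplying by $\td(Y)$ and integrating over $Y$, we obtain from Grothendieck--Riemann--Roch that
\[
\Pi(\ch(K))=-r-c\,\overline\sigma_{U'}\otimes\sigma_U.
\]
So $\ch_2$ is the only component of positive degree which survives, and the total Chern class of $-K$ maps to $\exp(-c\,\overline\sigma_{U'}\otimes\sigma_U)$. Therefore
\[
\Pi(c_{2j}(-K))=\frac{(-c)^j}{j!}\ \overline\sigma_{U'}^{\,j}\otimes\sigma_U^j.
\]
This is nonzero by Theorem \ref{thm:form}, a contradiction.
\end{proof}

\subsection{Stability of cones}

Identify $\Lambda_\R$ with $\C$ through $Z$. Let $E$ be stable of class $v$ and phase $\phi$. Define $\Xi(E)\subset\Lambda$ to be the set of $p$ satisfying at least one of these conditions:
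\begin{enumerate}[label=(\roman*)]
\item there is a nonzero morphism $F\ra E$, with $F$ stable of class $p$ and of phase in $(\phi-1,\phi)$;
\item there is a nonzero morphism $E\ra G$, with $G$ stable of class $v-p$ and of phase in $(\phi,\phi+1)$.
\end{enumerate}
This set lies in the open half-plane on the clockwise side of $v$. Write $\Delta(p)$ for the closed triangle with vertices $0,p,v$. We call $p$ \emph{minimal} if $\Xi(E)\cap\Delta(p)=\{p\}$.

\begin{Lem}\label{lem:cone}
Let $p\in\Xi(E)$ be minimal. Every morphism as in (i) has stable cone, and every morphism as in (ii) has stable fibre. In particular, $p$ satisfies (i).
\end{Lem}

\begin{proof}
Let $f\colon F\ra E$ be as in (i), let $\phi_1$ be the phase of $F$, and let $G$ be the cone of $f$. As an extension of $F[1]$ by $E$, the object $G$ has all its Harder--Narasimhan phases in $[\phi,\phi_1+1]$. This interval has length less than one. The class $v-p$ has a phase $\phi_2$ in its interior.

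Choose a stable quotient $G'$ of the last Harder--Narasimhan factor of $G$, of the same phase $\phi'$ as that factor. Then $\phi\leq\phi'\leq\phi_2$. There is an exact triangle $G''\ra G\ra G'$ in which $G''$ has phases in $[\phi',\phi_1+1]$.

The composite $g\colon E\ra G\ra G'$ is nonzero. Otherwise $G\ra G'$ would factor through $F[1]$, whose phase exceeds $\phi'$. Moreover $\phi'\neq\phi$, since otherwise $g$ would be an isomorphism, although $gf=0$. Hence
\[
p'\coloneqq v-v(G')=p+v(G'')
\]
belongs to $\Xi(E)$. Since $\phi<\phi'\leq\phi_2$, the first expression puts $p'$ in the angle of $\Delta(p)$ at $v$. The second puts it in the closed half-plane bounded by $\R p$ which contains $v$. Thus $p'\in\Delta(p)$. Minimality gives $v(G'')=0$, so $G''=0$ and $G$ is stable.

The statement about (ii) follows by reversing all arrows, using a stable subobject of the first Harder--Narasimhan factor of the fibre. That fibre maps nontrivially to $E$, since $E$ is not a direct summand of $G$. So (ii) implies (i).
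\end{proof}

\begin{Def}
A vector $p\in\Lambda\setminus\R v$ is \emph{admissible} for $v$ if it is primitive or twice a root, and
\[
p^2\leq v^2,\qquad (v-p)^2\leq v^2,\qquad (p,v-p)\leq1.
\]
It is \emph{strictly admissible} if the first two inequalities are strict.
\end{Def}

\begin{Prop}\label{prop:triangle}
Let $p$ be admissible for $v$, and let $U$ be a chart of class $v$. There are a decomposition $v=v_1+v_2$ and a smooth irreducible variety $T$ carrying a family of exact triangles $E_1\ra E\ra E_2$ of stable objects of classes $v_1,v,v_2$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item The map $T\ra U\times M(v_1)\times M(v_2)$ has injective differential, and each of its three components is a submersion.
\item $\dim T\geq n(v)+n(v_1)+n(v_2)$.
\item If $p$ is strictly admissible, then $v_1^2<v^2$ and $v_2^2<v^2$.
\item If $p,v$ is a basis of $\Lambda$, then $\{v_1,v_2\}=\{p,v-p\}$.
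\end{enumerate}
\end{Prop}

\begin{proof}
For a fixed lattice point, membership in $\Xi(E)$ is a constructible condition on $E\in U$. So $\Xi(E)$ is the same set $\Xi$ for all very general $E\in U$.

The space $M(p)$ is nonempty by Theorem \ref{thm:moduli} and Lemma \ref{lem:twice}. Admissibility gives
\[
0<(p,v)\leq p^2+1<2n(p)\leq2n(v).
\]
Apply Proposition \ref{prop:BN} to $U$ and a chart of class $p$, in the order dictated by their phases. It shows that $\Xi$ contains whichever of $p$ and $v-p$ lies on the clockwise side of $v$. Call this vector $p_0$.

Choose $v_1\in\Xi\cap\Delta(p_0)$ as close as possible to the line $\R v$, and put $v_2=v-v_1$. Then $v_1$ is minimal. It is a convex combination of $0,p_0,v$ in which $p_0$ has positive weight. By convexity of the norm, $v_1^2\leq v^2$ and $v_2^2\leq v^2$, with strict inequalities in case (c). In case (d), the only lattice points of $\Delta(p_0)$ are its vertices, so $v_1=p_0$.

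Write $n,n_1,n_2$ for $n(v),n(v_1),n(v_2)$. By Lemma \ref{lem:cone}, there is a chart $U_1$ of class $v_1$ such that the locus $\{\Hom(E_1,E)\neq0\}\subset U_1\times U$ has a component dominating $U$. Consider any such component. Over a dense smooth open subset $T$ of it, we can choose a family of nonzero morphisms $E_1\ra E$. Their cones $E_2$ are stable at very general points by Lemma \ref{lem:cone}, and hence everywhere after shrinking $T$. The two-forms of the three families satisfy
\[
\sigma=\sigma_1+\sigma_2
\]
on $T$. Here $\sigma$ has generic rank $2n$, and $\sigma_k$ has rank at most $2n_k$. Therefore $n\leq n_1+n_2$, which means $(v_1,v_2)\leq1$ by (\ref{eq:n}).

It follows that $0<(v_1,v)<2n_1\leq2n$. We can thus apply Proposition \ref{prop:BN} a second time, now to $U_1$ and $U$. It allows us to choose the component so that it dominates both factors, and it gives
\[
\dim T\geq2n+2n_1-(v_1,v)-1=n+n_1+n_2.
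\]
Finally, $\sigma_2=\sigma-\sigma_1$ is the restriction to $T$ of a symplectic form on $U_1\times U$. Its rank is therefore at least $2\dim T-2(n+n_1)\geq2n_2$. So $T\ra M(v_2)$ is a submersion. Shrinking $T$ once more gives (a).
\end{proof}

\section{The moduli spaces of dimension four}\label{sec:four}

The induction starts with the roots. For lines on cubic fourfolds the next statement is known \cite{SY}, and conics on Gushel--Mukai fourfolds are treated in \cite{Zha}. We give a proof in our setting.

\begin{Prop}\label{prop:base}
If $\lambda$ is a root, then $t(x)\in S_2$ for all $x\in M(\lambda)$.
\end{Prop}

\begin{proof}
Write $X=M(\lambda)$. By Lemma \ref{lem:spread}, we may assume that $x$ is general.

We first record a consequence of Proposition \ref{prop:triangle}. Suppose that a tangent vector of $T$ is killed by two of the three projections. Since $\sigma=\sigma_1+\sigma_2$, it lies in the kernel of the third form. The third projection is a submersion onto a symplectic space, so it kills the vector too. Thus $T$ is generically finite onto its image in the product of any two of the factors.

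\medskip\noindent\emph{Cubic fourfolds.}
Write $\lambda=\lambda'+\lambda''$ as a sum of two roots. Then $\lambda'$ is admissible for $\lambda$, and the two form a basis. Taking the closure of the image of $T$, we get an irreducible subvariety
\[
Q\subset X\times M(\lambda')\times M(\lambda''),\qquad\dim Q\geq6,
\]
on which $t(x)=t(x')+t(x'')$. A component of the fibre over a general $x$ has dimension at least two, and it is generically finite onto its image in each of the other factors. The ample divisors $D_{\lambda'}$ and $D_{\lambda''}$ pull back to nef and big classes on it, so their preimages meet. Hence $t(x)\in S_2$.

\medskip\noindent\emph{Gushel--Mukai fourfolds.}
Let $\lambda'$ be a root orthogonal to $\lambda$, and consider the sixfold $M=M(\lambda+\lambda')$. The vector $\lambda$ is admissible for $\lambda+\lambda'$, and the two form a basis. We get an irreducible closed subvariety
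\[
Q\subset M\times X\times M(\lambda'),\qquad\dim Q\geq7,
\]
on which $t(y)=t(x)+t(x')$. Its image in $X\times M(\lambda')$ has dimension at least seven and dominates $X$. The fibre of this image over a general $x$ contains a divisor of $M(\lambda')$. That divisor is ample, so it meets every ruling of $D_{\lambda'}$.

Put $B=B_{\lambda'}$. We have shown that for general $(x,b)\in X\times B$ there is $y\in M$ with $t(y)=t(x)+t(b)$. As in Lemma \ref{lem:spread}, there is a smooth projective variety $\Gamma$ with a generically finite surjection $(x,b)\colon\Gamma\ra X\times B$ and a morphism $\pi\colon\Gamma\ra M$ on which this relation holds. Then $\pi^*\sigma_M=x^*\sigma_X+b^*\sigma_B$, so $\pi$ is generically finite. Moreover,
\[
x^*\sigma_X\wedge\pi^*\sigma_M^2=\tfrac23\,\pi^*\sigma_M^3.
\]
The trace $\pi_*x^*\sigma_X$ is a multiple of $\sigma_M$, so it equals $\frac23\deg(\pi)\,\sigma_M$. In particular, it is nondegenerate.

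For a general $y\in M$, each point of $\pi^{-1}(y)$ gives a plane $d\pi(\ker dx)\subset T_yM$. These planes are not all equal, since a common plane would lie in the kernel of the trace. Hence $\Gamma\times_M\Gamma$ has a component dominating $M$ on which the two planes are generically different. On a resolution of this component we have
\[
t(x_1)+t(b_1)=t(x_2)+t(b_2),
\]
and $x_2$ is not constant along the general fibre of $x_1$.

Let $V$ be a component of that fibre through a general point. It is a smooth projective surface, generically finite over $B$ via $b_1$. On $V$, the class $b_1^*C_{\lambda'}$ is nef and big, while $x_2^*D_\lambda$ is nef and numerically nonzero. Their product is positive by the Hodge index theorem. So there is a point with $b_1\in\Supp C_{\lambda'}$ and $x_2\in D_\lambda$. There $t(x_1)=t(x_2)+t(b_2)\in S_2$.
\end{proof}

\section{The moduli spaces of arbitrary dimension}\label{sec:main}

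We now prove our two main theorems.

\begin{Thm}\label{thm:cycle}
Let $Y$ be a very general cubic or Gushel--Mukai fourfold. Every object $E\in\A$ satisfies
\[
t(E)\in S_{d(E)},\qquad d(E)\coloneqq\tfrac12\dim\Ext^1(E,E).
\]
\end{Thm}

\begin{Thm}\label{thm:main}
Let $X$ be a polarized hyper-K\"ahler manifold of Kuznetsov type and of dimension $2n$.
\begin{enumerate}[label=(\alph*)]
\item For each $0\leq i\leq n$, it contains a subvariety of codimension $i$ swept out by constant cycle subvarieties of dimension $i$.
\item It is surface decomposable, and it is swept out by Lagrangian subvarieties.
\end{enumerate}
\end{Thm}

\subsection{Reduction to two lattice statements}

Theorem \ref{thm:cycle} will follow from the next two propositions, which are proved in Sections \ref{sec:A2} and \ref{sec:A1}. Together with Proposition \ref{prop:triangle}, they also give Theorem \ref{intro:triangle}.

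\begin{Prop}\label{prop:A2}
Every $v\in A_2$ with $v^2>2$ has a strictly admissible vector.
\end{Prop}

\begin{Prop}\label{prop:A1}
Every $v\in A_1^{\oplus2}$ with $v^2>2$ has a strictly admissible vector.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{thm:cycle}]
First let $E$ be stable of class $v$, so that $d(E)=n(v)\eqqcolon n$. We use induction on $v^2$. The case $v^2=2$ is Proposition \ref{prop:base}.

Suppose that $v^2>2$, and let $U$ be a chart containing $E$. Apply Proposition \ref{prop:triangle} to a strictly admissible vector, and write $n_k=n(v_k)$. By induction, $t(E_k)\in S_{n_k}$ at all points of $T$. Apply Lemma \ref{lem:spread} to the two families in turn. After replacing $T$ by a generically finite cover, we get morphisms
\[
b'\colon T\ra B_1\times\cdots\times B_{n_1},\qquad b''\colon T\ra B_{n_1+1}\times\cdots\times B_{n_1+n_2}
\]
with $t(E_1)=t(b')$ and $t(E_2)=t(b'')$.

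The form $\sigma_k$ has generic rank $2n_k$. By Lemma \ref{lem:spread}(b), both morphisms are dominant, and at a general point their differentials have the same kernels as those of $T\ra M(v_1)$ and $T\ra M(v_2)$. By Proposition \ref{prop:triangle}(a), the morphism $T\ra U\times\prod B_j$ therefore has injective differential at a general point.

Take a general point of $T$, with image $u\in U$, and consider the component of the fibre $T_u$ through it. The closure $V$ of its image in $\prod B_j$ meets $\prod B_j^\circ$, and
\[
\dim V=\dim T-2n\geq n_1+n_2-n.
\]
On $V$, the function $t$ has the constant value $t(u)$. Lemma \ref{lem:cut} gives $t(u)\in S_n$. This holds for general $u$, so it holds for all $u\in U$ by Lemma \ref{lem:spread}(a).

Next let $E$ be semistable of class $v$, with Jordan--H\"older factors of classes $v_1,\dots,v_k$. These are positive multiples of one vector, so $(v_i,v_j)\geq2$. By (\ref{eq:n}),
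\[
\sum_j n(v_j)\leq n(v)\leq v^2/2+\dim\Hom(E,E)=d(E).
\]
Since $t$ is additive, $t(E)\in S_{d(E)}$.

Finally, Mukai's lemma \cite[Lemma 2.5]{BB} states that $d(E')+d(E'')\leq d(E)$ for an exact triangle $E'\ra E\ra E''$ with $\Hom(E',E'')=0$. Its proof uses only that the Serre functor is $[2]$. Applying it along the Harder--Narasimhan filtration gives the result for every $E$.
\end{proof}

\begin{Cor}\label{cor:SY}
Let $Y$ be a very general cubic fourfold, and let $D$ be a uniruled prime divisor in its Fano variety of lines $F(Y)$. For every $E\in\A$, the class $\ch_3(E)$ is congruent modulo $\Q H^3$ to a sum of $d(E)$ classes $\pm[l]$ with $l\in D$.
\end{Cor}

\begin{proof}
For one root $\lambda$, projecting twisted structure sheaves of lines to $\A$ gives an isomorphism $F(Y)\cong M(\lambda)$ \cite{LPZ}. The object attached to $l$ has Chern character $\pm[l]$ modulo $\Q[H]$.

Let $\Phi$ be the autoequivalence of $\A$ given by tensoring with $\O_Y(H)$ and mutating through $\O_Y$. It permutes the three pairs of opposite roots cyclically \cite{Huy}. It preserves Chern characters modulo $\Q[H]$, because $H\cdot\CH^*(Y)_\Q\subset\Q[H]$ for a hypersurface. The last two paragraphs of the preceding proof show that every object with $d(E)=2$ is stable. Hence $\Phi$ and the shift identify each $M(\lambda)$ with $F(Y)$, with Chern characters $\pm[l]$ modulo $\Q[H]$.

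Under these identifications, take $D_\lambda=D$. For $Z_\lambda$, take the rational surface of lines in a five-nodal hyperplane section \cite{Voi08}. Its lines satisfy $3[l]=H^3$, as one sees from a plane section consisting of three lines. Then $R=\Q[H]$, and Theorem \ref{thm:cycle} applies.
\end{proof}

Shen and Yin state their conjecture for $c_3(E)$, which is $2\ch_3(E)$ modulo $\Q H^3$. Their formulation follows, since $\CH_1(Y)$ is torsion free and each step of their filtration is closed under multiplication by integers \cite[Section 1]{SY}.

\subsection{The hexagonal lattice}\label{sec:A2}

\begin{proof}[Proof of Proposition \ref{prop:A2}]
Use a basis of two roots with product $1$, and put $Q(a,b)=a^2+ab+b^2$. Then $v^2=2Q(v)$ and
\[
(p,v-p)=Q(v)-Q(p)-Q(v-p).
\]
After an isometry, $v=(a,b)$ with $a\geq b\geq0$. All the vectors $p$ below are primitive.

For $v=(1,1)$, take $p=(1,0)$. The values of $Q$ at $v,p,v-p$ are $3,1,1$. For $v=(2,1)$, take $p=(2,-1)$. The values are $7,3,4$. For $v=(a,0)$ with $a\geq2$, take $p=(1,a-1)$. The values are $a^2$, $a^2-a+1$ and $(a-1)^2$. In each case $p$ is strictly admissible.

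In the remaining cases, $b\geq1$, and either $a\geq3$ or $v=(2,2)$. Put $s=\lceil a/2\rceil$ and $y=b+s$, and take
\[
p=(-1,y),\qquad v-p=(a+1,-s).
\]
Since $a\geq2$, we have
\[
Q(p)=\Big(y-\frac12\Big)^2+\frac34<\Big(b+\frac a2\Big)^2+\frac{3a^2}4=Q(v).
\]
Next, $Q(v-p)\leq(3(a+1)^2+1)/4$. For $a\geq3$, this is less than $a^2+a+1\leq Q(v)$. For $v=(2,2)$, it equals $7<12$. Finally, $s\geq a/2$ and $y\leq(3a+1)/2$ give
\[
(p,v-p)=(a+1)(y-2)-s(2y-1)\leq y-\frac{3a}2-2<0.\qedhere
\]
\end{proof}

\subsection{The square lattice}\label{sec:A1}

\begin{proof}[Proof of Proposition \ref{prop:A1}]
In a basis of orthogonal roots, the pairing is twice the dot product. After an isometry, $v=(a,b)$ with $a\geq b\geq0$. For $v=(1,1)$ or $(2,1)$, take $p=(0,1)$. For $v=(2,2)$, take $p=(2,0)$, which is twice a root. In these cases $p$ and $v-p$ are nonzero and orthogonal, so $p$ is strictly admissible.

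In the remaining cases, $a\geq2$ and $2b+2<a^2$. Let $s$ be the least positive integer with $s(b+s)\geq a-1$, so that
\begin{equation}\label{eq:s}
(s-1)(b+s-1)\leq a-2.
\end{equation}
Take the primitive vector $p=(1,b+s)$. Then $v-p=(a-1,-s)$, and $(p,v-p)\leq0$ by the choice of $s$.

By (\ref{eq:s}), we have $s^2\leq2(s-1)^2+2\leq2a-2$. Hence $(a-1)^2+s^2<a^2$, which gives $(v-p)^2<v^2$. The inequality $p^2<v^2$ is equivalent to $1+2bs+s^2<a^2$. For $s=1$, this is $2b+2<a^2$. For $s\geq2$, it follows from
\[
2bs+s^2\leq4(s-1)(b+s-1)\leq4(a-2)<a^2-1.\qedhere
\]
\end{proof}

\subsection{Voisin's conjectures}\label{sec:voisin}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{The very general member.}
Let $X=M(v)$ with $v$ primitive, and let $h$ be an ample class on $X$. Theorem \ref{thm:cycle} and Lemma \ref{lem:spread} give a smooth projective variety $\Gamma$ and generically finite surjections
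\[
\pi\colon\Gamma\ra X,\qquad b\colon\Gamma\ra B_1\times\cdots\times B_n
\]
with $t\circ\pi=t\circ b$. Then $\pi^*\sigma_X=\sum b_j^*\sigma_{B_j}$, so $X$ is surface decomposable.

Fix $i$. General members of very ample multiples of $A_1,\dots,A_i$ cut out a nonempty subvariety of codimension $i$ in $\Gamma$, on which $\pi$ is generically finite. By (\ref{eq:compare}),
\[
b_1^*C_1\cdots b_i^*C_i\cdot(\pi^*h)^{2n-i}>0.
\]
Hence $\bigcap_{j\leq i}b_j^{-1}(\Supp C_j)$ has an irreducible component $W$ with $\dim\pi(W)\geq2n-i$.

Let $W'$ be the image of $W$ in $X\times B_{i+1}\times\cdots\times B_n$. It is irreducible of dimension at least $2n-i$. So every component of every nonempty fibre of $W'\ra\prod_{j>i}B_j$ has dimension at least $i$. Each such component is a subvariety of $X$ on which $t$ is constant. By Lemma \ref{lem:mumford} and Theorem \ref{thm:MZ}, it is a constant cycle subvariety. These subvarieties sweep out $\pi(W)$. The codimension of $\pi(W)$ is then exactly $i$, by the bound recalled in the introduction. This proves (a) for $M(v)$.

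\medskip\noindent\emph{Specialization of (a).}
Any $X$ of Kuznetsov type is a fibre of a smooth projective family $\mathcal X\ra S$ over a smooth connected curve, whose very general fibre is of the kind just treated. Consider the effective $i$-cycles in the fibres whose supports consist of rationally equivalent points. Rational equivalence is preserved under specialization, so these cycles form a countable union of closed subsets of the relative Chow variety. Each of these subsets is projective over $S$, and sweeps out a closed subset $\mathcal W_\alpha\subset\mathcal X$. Some $\mathcal W_\alpha$ has fibres of dimension at least $2n-i$ over uncountably many points of $S$. By upper semicontinuity, this holds over every point. This proves (a) for $X$.

\medskip\noindent\emph{Specialization of (b).}
For a very general fibre $X_s$, we first arrange that the surfaces map to $X_s$. Let $B_j'$ be a component of a general fibre of $\Gamma\ra\prod_{k\neq j}B_k$. It is generically finite over $B_j$, and the pullbacks of $\sigma_{X_s}$ and $\sigma_{B_j}$ agree on it. After base change to $\prod B_j'$, we obtain an irreducible subvariety $\Gamma_s\subset X_s^{n+1}$ of dimension $2n$ with three properties:
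\begin{itemize}
\item it dominates the factor with index $0$;
\item its image in each of the other $n$ factors has dimension at most two;
\item the form $\eta=\mathrm{pr}_0^*\sigma-\sum_{j\geq1}\mathrm{pr}_j^*\sigma$ vanishes on it.
\end{itemize}

By countability of the components of the relative Chow variety, after a finite base change we may assume that the $\Gamma_s$ belong to one algebraic family of cycles. Consider the limit cycle in $X^{n+1}$. Its degree over the factor with index $0$ is positive, so one of its components $\Gamma_0$ dominates that factor. The other projections of $\Gamma_0$ have dimension at most two.

For a K\"ahler class $\kappa$, the integral of $\eta\wedge\overline\eta\wedge\kappa^{2n-2}$ over the limit cycle is zero by continuity. Each component contributes a nonnegative amount, which is zero only if $\eta$ vanishes on it. Hence $\eta|_{\Gamma_0}=0$. As $\mathrm{pr}_0^*\sigma$ has generic rank $2n$, the other projections of $\Gamma_0$ are surfaces, and $\Gamma_0$ is generically finite over their product. Resolving singularities gives a surface decomposition of $X$.

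Finally, in a surface decomposition of $X$, take the preimage in $\Gamma$ of a product of general very ample curves. Its image in $X$ is Lagrangian, and these images sweep out $X$.
\end{proof}

\section{Further questions}\label{sec:future}

\subsection*{Other polarizations}
Section \ref{sec:triangles} uses that $\Lambda$ is positive definite of rank two, but it does not use the particular form of $\Lambda$. For other binary lattices, however, the shortest vectors can have large square, and they have no strictly admissible vector. Extending Theorem \ref{thm:main} to all polarized manifolds of K3$^{[n]}$-type along these lines would require a separate argument for the moduli spaces attached to such vectors.

\subsection*{Special cubic fourfolds}
For a special cubic fourfold, the numerical Grothendieck group of $\A$ is indefinite, and the square of the Mukai vector no longer controls the size of a triangle. Theorem \ref{thm:main} includes the special members of the polarized families, but our argument does not reach classes outside $A_2$. It would be useful to know whether another choice of triangles gives the conjecture of Shen and Yin for those classes.

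\subsection*{Singular moduli spaces}
Theorem \ref{thm:cycle} holds for non-primitive $v$. With Lemma \ref{lem:spread}, it gives a generically finite correspondence, compatible with the two-forms, between each component of $M(v)$ and a product of surfaces. One may ask whether Conjecture \ref{conj:A} holds for the singular spaces of semistable objects. The missing ingredient is an analogue of Theorem \ref{thm:MZ}.

\end{document}
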